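\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sp}{\mathcal S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fr}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}

\title[Failure of Ditkin's condition]{Failure of Ditkin's condition for the circle, the Cantor set, and other thin sets}
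\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 43A45; Secondary 42A63, 43A46, 28A78}
\keywords{Ditkin sets, spectral synthesis, sets of uniqueness, Hausdorff measure, Helson sets}

\begin{document}

\begin{abstract}
A closed set $E\subset\R^d$ is a Ditkin set if every function $f$ in the Fourier algebra that vanishes on $E$ is a limit of products $uf$, where $u$ vanishes near $E$.
Herz proved in the 1950s that the circle and the middle-third Cantor set are sets of spectral synthesis.
We prove that neither is a Ditkin set.

More generally, every nowhere dense Ditkin set is a set of uniqueness.
If a Ditkin set has positive and locally finite $\alpha$-dimensional Hausdorff measure, then $\alpha$ is an integer and almost all of the set lies in countably many affine $\alpha$-planes.

As applications, a closed connected $C^2$ submanifold is a Ditkin set exactly when it is affine, and a compact Helson set is a Ditkin set exactly when it is countable.
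\end{abstract}
\maketitle

\section{Introduction and main results}

Let $A=A(\R^d)$ be the algebra of Fourier transforms of integrable functions, and suppose that $f\in A$ vanishes on a closed set $E$.
Can $f$ be cut off near $E$ at an arbitrarily small cost in norm?
For thin sets, we show that a positive answer for all $f$ forces strong additive structure on $E$.

Write $\II(E)$ for the ideal of functions in $A$ that vanish on $E$, and $\JJ(E)$ for the ideal of those with compact support disjoint from $E$.
The set $E$ is a \emph{set of synthesis} if $\JJ(E)$ is dense in $\II(E)$.
The question above asks for more.

\begin{definition}
A closed set $E\subset\R^d$ is a \emph{Ditkin set} if for every $f\in\II(E)$ and $\eps>0$ there is $u\in\JJ(E)$ with $\norm{f-uf}_A<\eps$.
\end{definition}

These sets are also called Calder\'on sets, $C$-sets, or Wiener--Ditkin sets.
Points, affine subspaces, and polytopes are Ditkin sets, and so are closed countable unions of Ditkin sets; see \cite[Section~7.5]{Rudin} and \cite{Benedetto,RS}.
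Schwartz \cite{Schwartz} showed that spheres in $\R^d$ fail synthesis for $d\ge3$, and Malliavin \cite{Mal59} found sets that fail it in every dimension.
On the other hand, Herz proved synthesis for the middle-third Cantor set \cite{Herz56} and for the circle \cite{Herz58}, and Varopoulos \cite{Var} proved it for totally disconnected Kronecker sets.

However, these proofs do not approximate $f$ by its own multiples.
Whether the circle and the Cantor set are Ditkin sets are old questions, and we know of no published answer to either.
The closest negative results concern other properties.
Rosenthal \cite{Ros} showed that nowhere dense \emph{strong} Ditkin sets, for which one sequence of cutoffs serves every $f$, lie in the coset ring.
That hypothesis gives uniformly bounded operators, which Ditkin's condition does not.
Malliavin \cite{Mal62} showed that every set of multiplicity has a closed \emph{subset} that fails synthesis.
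This does not decide the question either, since Ditkin's condition does not pass to subsets.

We answer both questions by solving a division problem.
A \emph{pseudomeasure} is a tempered distribution $T$ with $\check T\in L^\infty(\R^d)$.
It is a \emph{pseudofunction} if $\check T\in C_0(\R^d)$.
A closed set is a \emph{set of uniqueness} if it supports no nonzero pseudofunction, and a set of multiplicity otherwise.

\begin{theorem}\label{thm:null}
Let $E\subset\R^d$ be closed with Lebesgue measure zero.
Every pseudofunction $S$ supported in $E$ can be written as
\[
 S=fT,\qquad f\in\II(E),\quad T\text{ a pseudomeasure}.
\]
In particular, if $E$ is a Ditkin set, then $E$ is a set of uniqueness.
\end{theorem}

\begin{corollary}\label{cor:circle}
The unit circle in $\R^2$ is not a Ditkin set.
\end{corollary}
\begin{proof}
Normalized arclength has Fourier transform $J_0(2\pi|x|)$, which tends to zero at infinity.
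\end{proof}

The Cantor set is a set of uniqueness, so it requires a different obstruction.
By a \emph{perfect set} we mean a nonempty compact set without isolated points.
A \emph{portion} of it is a nonempty relatively open subset.

\begin{theorem}\label{thm:sums}
Let $E\subset\R^d$ be a Ditkin set and let $P\subset E$ be perfect.
Then there are $k\ge1$ and portions $P_0,\ldots,P_{2k}$ of $P$ such that
\begin{equation}\label{eq:sums}
 P_0-P_1+P_2-\cdots+P_{2k}\subset E.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:cantor}
The middle-third Cantor set is not a Ditkin set.
Every nowhere dense Ditkin set in $\R^d$ has Lebesgue measure zero and is a set of uniqueness.
\end{corollary}
\begin{proof}
Each portion of the Cantor set $K$ contains a translate of $3^{-j}K$ for all large $j$, and $K+K=[0,2]$.
Thus for $P=K$ the left side of \eqref{eq:sums} has interior, and the inclusion fails.
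If $E$ has positive measure, let $P$ be the support of Lebesgue measure restricted to a compact subset of $E$ of positive measure.
By Steinhaus's theorem, the left side of \eqref{eq:sums} again has interior.
Hence a nowhere dense Ditkin set is null, and Theorem~\ref{thm:null} applies.
\end{proof}

When the Hausdorff measure $\HH^\alpha$ of $E$ is locally finite, the inclusion \eqref{eq:sums} forces flatness.

\begin{theorem}\label{thm:flat}
Let $0<\alpha\le d$, and let $E\subset\R^d$ be a Ditkin set whose compact subsets have finite $\HH^\alpha$ measure.
\begin{enumerate}
\item[(i)] If $\alpha$ is not an integer, then $\HH^\alpha(E)=0$.
\item[(ii)] If $\alpha$ is an integer, then countably many affine $\alpha$-planes cover $\HH^\alpha$-almost all of $E$.
\end{enumerate}
\end{theorem}

No curvature, self-similarity, or Fourier decay is assumed here.

\subsection*{Proof outline}
Our argument shares two devices with the method used by Cao and Pham \cite{CP} to prove $L^p$ uniqueness for fractal Fourier supports.
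They use cutoffs $b_Q$ with $\norm{\check b_Q}_1\lesssim1$ and $\norm{\check b_Q}_\infty\lesssim|Q|$, so that a cover is charged through the volumes of its pieces.
They combine unrelated scales by the ordered products of Harvey and Polking \cite{HP}.
We apply similar devices to the complement of $E$, the first only for Theorem~\ref{thm:null}.
\begin{enumerate}
\item[(i)] \emph{Approximate division.}
We write a given $h$ as $gV$ up to a small error, with $g\in\JJ(E)$ and with bounds independent of the error.
For Theorem~\ref{thm:null}, each cutoff enters $g$ multiplied by its volume and enters $V$ divided by its volume.
For Theorem~\ref{thm:sums}, the cutoffs are weighted by the coefficients of a Riesz product.
\item[(ii)] \emph{Assembly across scales.}
Iteration gives a series $S=\sum_l f_l\chi_lT_l$ with $f_l\in\JJ(E)$.
The ordered products $\chi_l$ keep each term away from the supports of all but the most recent $f_i$.
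\item[(iii)] \emph{Reduction to one product.}
We multiply the $f_l$ by independent copies $X_l$ of Malliavin's function \cite{Mal59}.
The identities $X\delta(X)=0$ and $X\delta'(X)=-\delta(X)$ then remove the cross terms.
Distributions with uniformly small nonconstant Fourier coefficients play a similar role in the constructions of K\"orner \cite{Korner} and Kaufman \cite{Kaufman}.
\end{enumerate}

\subsection*{Organization}
Section~\ref{sec:prelim} prepares the tools for step (iii).
Section~\ref{sec:main} proves a general division criterion and deduces Theorems~\ref{thm:null} and~\ref{thm:sums}.
Theorem~\ref{thm:flat} is proved in Section~\ref{sec:flat}.
Applications and examples occupy Sections~\ref{sec:app} and~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We use $\check g(x)=\int e^{2\pi ix\cdot\xi}g(\xi)\,d\xi$ and $e_y(\xi)=e^{-2\pi iy\cdot\xi}$.
Thus multiplication by $e_y$ translates the inverse transform by $y$.
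Let $\BB$ be the algebra of Fourier transforms of finite measures, with $\norm g_\BB$ the total variation of $\check g$.
It contains $A$ as a closed ideal, with the same norm.

Write $PM$ and $PF$ for the spaces of pseudomeasures and pseudofunctions.
A norm without a subscript always means $\norm T=\norm{\check T}_\infty$.
For $g\in\BB$, the product $gT$ has inverse transform $\check g*\check T$, so $\norm{gT}\le\norm g_\BB\norm T$.

\begin{lemma}\label{lem:obstruction}
Suppose that $f\in\II(E)$, $T\in PM$, and $fT$ is nonzero and supported in $E$.
Then $E$ is not a Ditkin set.
\end{lemma}
\begin{proof}
Let $u\in\JJ(E)$ and choose $v\in C_c^\infty(\R^d\setminus E)$ with $uv=u$.
Then $ufT=u(vfT)=0$, so $\norm{f-uf}_A\ge\norm{fT}/\norm T$.
\end{proof}

\subsection{Almost orthogonal characters}\label{sec:characters}
Let $\N=\{1,2,\ldots\}$, and let $\Lambda$ be the group of finitely supported integer arrays $m=(m_{i,k})_{i,k\in\N}$.
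Write $|m|_1$ and $|m|_\infty$ for the usual norms, and put
\[
 \omega(m)=\exp\bigl(-|m|_\infty^{1/2}\bigr).
\]
Then $\omega(m)\omega(m')\le\omega(m\pm m')$.
Given vectors $\lambda_{i,k}\in\R^d$, set $\fr m=\sum m_{i,k}\lambda_{i,k}$.

\begin{lemma}\label{lem:bessel}
Let $\mu$ be a probability measure on $\R^d$ without atoms.
The vectors $\lambda_{i,k}$ can be chosen so that
\begin{equation}\label{eq:bessel}
 \sum_{m\in\Lambda}\omega(m)\,\bigl|(\phi\mu)^\vee(x-\fr m)\bigr|^2\le2\norm\phi_{L^2(\mu)}^2
\end{equation}
for all $\phi\in L^2(\mu)$ and $x\in\R^d$.
\end{lemma}
\begin{proof}
Enumerate the pairs $(i,k)$ by a single index $r$.
Once $\lambda_1,\ldots,\lambda_{r-1}$ are chosen, consider
\[
 \Phi_r(\lambda)=\sum_{m\in\Z^r,\ m_r\ne0}\omega(m)^{1/2}
 \bigl|\check\mu(m_1\lambda_1+\cdots+m_{r-1}\lambda_{r-1}+m_r\lambda)\bigr|.
\]
By Wiener's lemma, the average of each term over $|\lambda|\le R$ tends to zero as $R\to\infty$.
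The weights are summable on $\Z^r$, so the same holds for $\Phi_r$.
Choose $\lambda_r$ with $\Phi_r(\lambda_r)\le2^{-r}$.
Then $\sum_{m\ne0}\omega(m)^{1/2}|\check\mu(\fr m)|\le1$.
Hence the Gram matrix of the vectors $\omega(m)^{1/2}e_{\fr m}$ in $L^2(\mu)$ has absolute row sums at most $2$.
By Schur's test its operator norm is at most $2$, which gives \eqref{eq:bessel}.
\end{proof}

Fix $\mu$ and such a choice of vectors.
For $T\in PM$ and $p\in\{1,2\}$, define
\[
 \norm T_{(p)}=\operatorname*{ess\,sup}_x\sum_{m\in\Lambda}\omega(m)^p|\check T(x-\fr m)|,
 \qquad \Sp=\{T:\norm T_{(1)}<\infty\}.
\]
We have $\norm T_{(2)}\le\norm T_{(1)}$ and $\norm{gT}_{(p)}\le\norm g_\BB\norm T_{(p)}$.

For $c:\Lambda\to\C$, let $\norm c_*=\sup_m|c(m)|/\omega(m)^2$.
If $\norm c_*$ and $\norm T_{(2)}$ are finite, define $c[T]\in PM$ by
\[
 (c[T])^\vee(x)=\sum_m c(m)\check T(x-\fr m).
\]
The unit mass $\delta_0$ at the origin acts as the identity.
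For $X\in\ell^1(\Lambda)$, put $X^\flat=\sum_mX(m)e_{\fr m}\in\BB$.
Absolute convergence and Fubini's theorem give
\begin{equation}\label{eq:calculus}
 \norm{c[T]}\le\norm c_*\norm T_{(2)},\qquad
 g\,c[T]=c[gT],\qquad X^\flat\,c[T]=(X*c)[T].
\end{equation}

Let $\Lambda_i\subset\Lambda$ consist of the arrays that vanish outside row $i$.
If $c_1,\ldots,c_s$ are supported in distinct subgroups $\Lambda_i$, their convolution is a tensor product, and
\begin{equation}\label{eq:tensor}
 \norm{c_1*\cdots*c_s}_*\le\norm{c_1}_*\cdots\norm{c_s}_*.
\end{equation}

\subsection{A quantitative form of Malliavin's example}
The sequences $a$ and $b$ below are normalized Fourier coefficients of $\delta(X)$ and $-\delta'(X)$ on an infinite torus.

\begin{lemma}\label{lem:block}
There is an absolute constant $C_0$ with the following property.
For every $i\in\N$ and $\eta>0$ there are functions $X,a,b,L$ supported in $\Lambda_i$ such that
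\[
 \norm X_{\ell^1}\le2,\qquad X*a=0,\qquad X*b=a,
\]
\[
 \norm{a-\delta_0}_*\le\eta,\qquad\norm{b-L}_*\le\eta,\qquad
 |L|\le C_0\mathbf 1_{\{|m|_1=1\}}.
\]
\end{lemma}
\begin{proof}
Identify $\Lambda_i$ with the dual group of $(\R/2\pi\Z)^\N$.
For a large integer $n$, set $\gamma_k=\min(1,n^2/k^2)$, so that $\sum_k\gamma_k\le2n$.
Let $Z(\theta)=\sum_k\gamma_k\cos\theta_k$, and let $X$ be the sequence of Fourier coefficients of $Z/n$.
The coefficients of $e^{itZ}$ are
\[
 c_t(m)=\prod_k i^{m_k}J_{m_k}(\gamma_kt),
\]
where $J_l$ is the Bessel function and $i$ now denotes the imaginary unit.
They satisfy $\partial_tc_t=in\,X*c_t$.

We need three bounds on $J_l$.
The functions $\cos(t\cos\theta)$ and $\sin(t\cos\theta)$ carry the even and odd harmonics of $e^{it\cos\theta}$, and their mean squares are $(1\pm J_0(2t))/2$.
Since $1-|J_0(2t)|\gtrsim\min(t^2,1)$, it follows that
\begin{equation}\label{eq:J1}
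 |J_l(t)|\le\exp\bigl(-c\min(t^2,1)\bigr)\qquad(l\in\Z)
\end{equation}
with an absolute $c>0$.
The standard bound $|J_l(t)|\le\min\{1,(|t|/2)^{|l|}/|l|!\}$ gives
\begin{equation}\label{eq:J2}
 |J_l(t)|\le|t|^s\quad(0\le s\le|l|),\qquad
 |J_l(t)|\le\exp\bigl(C|t|^{1/2}-8|l|^{1/2}\bigr).
\end{equation}
For the last inequality, consider separately $|l|\ge e^9|t|$ and $|l|<e^9|t|$.

Counting the indices $k\le n\max(1,|t|^{1/2})$ shows that
\[
 \sum_k\min(\gamma_k^2t^2,1)\ge\tfrac n2\min(t^2,|t|^{1/2}).
\]
Put $\Theta(t)=\exp\bigl(C|t|^{1/2}-\tfrac{cn}2\min(t^2,|t|^{1/2})\bigr)$.
Apply \eqref{eq:J2} to at most two factors of $c_t(m)$ and \eqref{eq:J1} to the others.
This gives
\begin{equation}\label{eq:ct}
 |c_t(m)|\lesssim|t|^s\Theta(t)\quad\bigl(s=\min(2,|m|_1)\bigr),\qquad
 |c_t(m)|\lesssim\omega(m)^8\Theta(t).
\end{equation}
For large $n$ and $0\le s\le3$, we have $\int|t|^s\Theta(t)\,dt\lesssim n^{-(s+1)/2}$.

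Let $\kappa=\int_\R c_t(0)\,dt$.
For $|t|\le1$, the bound $J_0(t)\ge1-t^2/4$ gives $c_t(0)\ge\max(0,1-nt^2/2)$.
The integral over $|t|>1$ is exponentially small in $n$.
Hence $\kappa\gtrsim n^{-1/2}$.
Define
\[
 a=\frac1\kappa\int_\R c_t\,dt,\qquad b=-\frac{in}\kappa\int_\R t\,c_t\,dt.
\]
The equation for $\partial_tc_t$ and integration by parts give $X*a=0$ and $X*b=a$.
Also $a(0)=1$, and $b(0)=0$ because $c_t(0)$ is even in $t$.

Let $L$ be the restriction of $b$ to $\{|m|_1=1\}$.
By \eqref{eq:ct}, $|L|\lesssim1$ and
\[
 |(a-\delta_0)(m)|+|(b-L)(m)|\lesssim\min\bigl(n^{-1/2},\,n^{1/2}\omega(m)^8\bigr)\le n^{-1/4}\omega(m)^2.
\]
It remains to take $n$ large.
\end{proof}

The sequence $L$ has many coefficients of unit size, so $L[T]$ may be much larger than $T$.
We remove its large values by a correction whose bound does not depend on $L$.

\begin{lemma}[Truncation]\label{lem:trunc}
Let $T\in\Sp$ and $|L|\le C_0\mathbf 1_{\{|m|_1=1\}}$.
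There is $W\in PM$ with
\[
 \norm{L[T]+W}\le2C_0\norm T,\qquad
 \norm W_{(2)}\le2e^2C_0\,\norm T_{(1)}^2/\norm T.
\]
The quotient is read as zero when $T=0$.
\end{lemma}
\begin{proof}
Assume $T\ne0$, and let $v,v'$ range over $\{m:|m|_1=1\}$.
Put $\tau_v(x)=|\check T(x-\fr v)|$ and $s=\sum_v\tau_v$.
Define $\check W=-(L[T])^\vee$ where $s>2\norm T$, and $\check W=0$ elsewhere.
The first bound is immediate.
Where $s>2\norm T$, we have $\sum_{v\ne v'}\tau_v\tau_{v'}\ge s^2-s\norm T\ge s\norm T$.
Therefore
\[
 |\check W|\le\frac{C_0}{\norm T}\sum_{v\ne v'}\tau_v\tau_{v'}\quad\text{almost everywhere}.
\]
Evaluate this at $x-\fr m$, multiply by $\omega(m)^2\le e^2\omega(m+v)\omega(m+v')$, and sum over $m$.
A nonzero difference $v-v'$ arises only from $(v,v')$ and $(-v',-v)$.
Thus the map $(m,v,v')\mapsto(m+v,m+v')$ is at most two-to-one, and the second bound follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:null} and~\ref{thm:sums}}\label{sec:main}

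Both theorems come from the following criterion, in which $\Sp$ is the space attached to some measure $\mu$ in Section~\ref{sec:characters}.

\begin{proposition}[Division criterion]\label{prop:division}
Let $E\subset\R^d$ be closed.
Let $\MM$ be a closed subspace of $PM$, stable under multiplication by $A$, in which $\MM\cap\Sp$ is dense.
Suppose there is $C$ such that for all $h\in\MM$ and $\eps>0$ there are $g\in\JJ(E)$ and $V\in\MM$ with
\begin{equation}\label{eq:approx}
 \norm g_A\le C,\qquad\norm V\le C\norm h,\qquad\norm{h-gV}<\eps.
\end{equation}
Then every $S\in\MM$ supported in $E$ equals $fT$ for some $f\in\II(E)$ and $T\in PM$.
\end{proposition}

After doubling $C$, it suffices to check \eqref{eq:approx} for nonzero $h$ in a dense subspace of $\MM$.

\subsection{Assembly across scales}
In this subsection, $E$, $\MM$, and $S$ are as in Proposition~\ref{prop:division}.

\begin{lemma}\label{lem:series}
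There are $f_l\in\JJ(E)$, $u_l\in C_c^\infty(\R^d\setminus E)$, $\chi_l\in\BB$, and $T_l\in\Sp$, for $l\in\N$, such that
\begin{enumerate}
\item[(i)] $\sum_l\norm{f_l}_A<\infty$ and $\sum_l\norm{\chi_l}_\BB\norm{T_l}<\infty$;
\item[(ii)] $S=\sum_lf_l\chi_lT_l$ in $PM$;
\item[(iii)] $u_if_i=f_i$, and $u_i\chi_l=0$ whenever $l\ge i+4$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct $h_j\in\MM$ with $h_j-S\in\Sp$, and $v_j\in C_c^\infty(\R^d\setminus E)$, starting from $h_1=S$ and $v_1=0$.
Write
\[
 \theta_j=\prod_{i<j}(1-v_i).
\]
Suppose that $h_j$ and $v_1,\ldots,v_j$ are known, so that $\theta_{j+1}$ is also known.
Choose $v_j'\in C_c^\infty(\R^d\setminus E)$ with $v_j'v_j=v_j$.
By \eqref{eq:approx} and density, there are $g_j\in\JJ(E)$ and $V_j\in\MM\cap\Sp$ with $\norm{g_j}_A\le C$ and $\norm{V_j}\le2C\norm{h_j}$ for which $h_{j+1}=h_j-g_jV_j$ is as small as we please.
We require
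\begin{equation}\label{eq:small}
 \norm{\theta_{j+1}}_\BB\norm{h_{j+1}}\le4^{-j},\qquad
 \norm{v_j'}_A\norm{\theta_j}_\BB\norm{v_jh_{j+1}}\le4^{-j}.
\end{equation}
Choose $\tilde u_j,v_{j+1}\in C_c^\infty(\R^d\setminus E)$ with $\tilde u_j=1$ on $\supp g_j\cup\supp v_j'$ and $v_{j+1}=1$ on $\supp\tilde u_j$.
This finishes the inductive step, and it ensures that $\tilde u_j\theta_{j'}=0$ for $j'\ge j+2$.

We have
\[
 \theta_jh_j-\theta_{j+1}h_{j+1}=g_j\theta_jV_j+v_j'\theta_j(v_jh_{j+1}).
\]
The left sides sum to $S$ by \eqref{eq:small}.
Since $v_jS=0$, the pseudomeasure $v_jh_{j+1}$ lies in $\Sp$.
Set
\[
 (f_{2j-1},T_{2j-1})=(g_j,V_j),\qquad(f_{2j},T_{2j})=(v_j',v_jh_{j+1}),
\]
and put $\chi_l=\theta_j$ and $u_l=\tilde u_j$ for $l\in\{2j-1,2j\}$.
Then (ii) and (iii) hold, and $\norm{f_l}_A\norm{\chi_l}_\BB\norm{T_l}\lesssim4^{-j}$.
If $f_l=0$, replace $T_l$ by zero.
Otherwise, move a scalar factor between $f_l$ and $T_l$ so that $\norm{f_l}_A=2^{-j}$.
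This gives (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:division}]
Take the sequences from Lemma~\ref{lem:series}, and put $F_n=\sum_{l\le n}f_l\chi_lT_l\in\Sp$.
Define
\[
 M_l=1+\norm{F_l}_{(2)}+\norm{\chi_l}_\BB\bigl(\norm{T_l}_{(2)}+\norm{T_l}_{(1)}^2/\norm{T_l}\bigr).
\]
For each $i$, choose $\eta_i>0$ subject to the finitely many conditions
\begin{equation}\label{eq:eta}
 \eta_i(1+\norm{u_i}_A)M_l\le2^{-i-l}\qquad(l\le i+3).
\end{equation}
Let $X_i,a_i,b_i,L_i$ be given by Lemma~\ref{lem:block} on $\Lambda_i$ with $\eta=\eta_i$.
Note that $\norm{a_i}_*+\norm{b_i}_*\lesssim1$.
Let $W_l$ be given by Lemma~\ref{lem:trunc} for $T_l$ and $L_l$.

For a finite set $\Gamma\subset\N$, let $u_\Gamma=\prod_{i\in\Gamma}u_i$, and let $d_\Gamma$ be the convolution of the sequences $a_i-\delta_0$ with $i\in\Gamma$.
In particular, $u_\varnothing=1$ and $d_\varnothing=\delta_0$.
By \eqref{eq:tensor} and \eqref{eq:eta},
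\begin{equation}\label{eq:tail}
 \sum_{\substack{\Gamma\ne\varnothing\\ \min\Gamma\ge l-3}}\norm{u_\Gamma}_\BB\norm{d_\Gamma}_*
 \le\exp(2^{-l}/M_l)-1\le2^{1-l}/M_l.
\end{equation}
We define $f=\sum_if_iX_i^\flat$ and $T=\sum_lU_l$, where
\[
 U_l=\sum_{\Gamma\not\ni l}\chi_lu_\Gamma\bigl((d_\Gamma*b_l)[T_l]+(d_\Gamma*a_l)[W_l]\bigr).
\]

\smallskip\noindent\textit{Convergence.}
The series for $f$ converges absolutely in $A$, so $f\in\II(E)$.
The term of $U_l$ with $\Gamma=\varnothing$ is
\[
 \chi_l\bigl(L_l[T_l]+W_l\bigr)+\chi_l(b_l-L_l)[T_l]+\chi_l(a_l-\delta_0)[W_l].
\]
By Lemma~\ref{lem:trunc} and \eqref{eq:calculus}, its norm is $\lesssim\norm{\chi_l}_\BB\norm{T_l}+\eta_lM_l$.
A term with $\Gamma\ne\varnothing$ vanishes unless $\min\Gamma\ge l-3$, by Lemma~\ref{lem:series}(iii).
The norms of these terms therefore sum to $O(2^{-l})$, by \eqref{eq:tail}.
Thus the double series for $T$ converges absolutely in $PM$.

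\smallskip\noindent\textit{The product.}
If $i\notin\Gamma$, then
\begin{equation}\label{eq:pair}
 f_iu_{\Gamma\cup\{i\}}=f_iu_\Gamma,\qquad d_\Gamma+d_{\Gamma\cup\{i\}}=a_i*d_\Gamma.
\end{equation}
Let $i\ne l$.
Pairing $\Gamma$ with $\Gamma\cup\{i\}$ gives
\[
 f_iU_l=\sum_{\Gamma\not\ni i,l}f_i\chi_lu_\Gamma\bigl((a_i*d_\Gamma*b_l)[T_l]+(a_i*d_\Gamma*a_l)[W_l]\bigr).
\]
Since $X_i*a_i=0$, it follows from \eqref{eq:calculus} that $f_iX_i^\flat U_l=0$.
For $i=l$, the identities $X_l*b_l=a_l$ and $X_l*a_l=0$, followed by \eqref{eq:pair}, give
\[
 f_lX_l^\flat U_l=\sum_{\Gamma\not\ni l}u_\Gamma(a_l*d_\Gamma)[f_l\chi_lT_l]
 =\sum_\Gamma d_\Gamma[u_\Gamma f_l\chi_lT_l].
\]
Summing over $l$, we obtain
\begin{equation}\label{eq:limit}
 fT=\lim_{n\to\infty}\Bigl(F_n+\sum_{\Gamma\ne\varnothing}d_\Gamma[u_\Gamma F_n]\Bigr).
\end{equation}
If $i\le n-3$, then $u_iF_n=u_iS-\sum_{l>n}u_if_l\chi_lT_l=0$.
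Hence only sets with $\min\Gamma>n-3$ contribute to the sum in \eqref{eq:limit}.
By \eqref{eq:tail}, that sum has norm at most $2^{1-n}$.
We conclude that $fT=\lim F_n=S$.
\end{proof}

\subsection{Periodic cutoffs and null sets}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
We apply Proposition~\ref{prop:division} with $\MM=PF$ and with $\mu$ a Gaussian measure.
If $\check T$ is continuous with compact support, then $|\check T|\lesssim|\check\mu|^2$, so $T\in\Sp$ by \eqref{eq:bessel}.
Thus $PF\cap\Sp$ is dense in $PF$.
Since $C_c^\infty(\R^d)$ is also dense, it remains to prove \eqref{eq:approx} for nonzero $h\in C_c^\infty(\R^d)$.

By dilating a fixed bump, choose $\varphi\in C_c^\infty$ with $\varphi h=h$ and $\norm\varphi_A\lesssim_d1$.
The set $E_0=E\cap\supp\varphi$ is compact and null.
Since $\check h$ is a Schwartz function, we can fix $N$ so large that
\begin{equation}\label{eq:lattice}
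 \sum_{j\in\Z^d}|\check h(x-Nj)|\le2\norm h\qquad(x\in\R^d).
\end{equation}

Fix a nonnegative $\psi\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one, and $\beta\in C_c^\infty((-2,2)^d)$ with $\beta\psi=\psi$.
For an integer $M\ge4$ and $k\in\{0,\ldots,M-1\}^d$, put
\[
 \psi_k(\xi)=\sum_{l\in k+M\Z^d}\psi(MN\xi-l)
 =M^{-d}\sum_{j\in\Z^d}e^{2\pi ij\cdot k/M}\check\psi(j/M)\,e_{Nj}(\xi).
\]
Define $\beta_k$ from $\beta$ in the same way.
Then $\sum_k\psi_k=1$ and $\beta_k\psi_k=\psi_k$.
The Fourier expansions, the bound $|\check\psi|\le1$, and \eqref{eq:lattice} give
\begin{equation}\label{eq:single}
 \norm{\beta_k}_\BB\lesssim_d1,\qquad\norm{\psi_kh}\le2M^{-d}\norm h.
\end{equation}
These are periodic versions of the single-cutoff estimates in \cite{CP}.

Let $G$ be the set of $k$ for which $\supp\beta_k$ misses $E_0$.
As $E_0$ is compact and null, only $o(M^d)$ of the cubes $(l+[-2,2]^d)/(MN)$, $l\in\Z^d$, meet it as $M\to\infty$.
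So $o(M^d)$ indices lie outside $G$, and \eqref{eq:single} gives
\begin{equation}\label{eq:bad}
 \Bigl\|h-\sum_{k\in G}\psi_kh\Bigr\|\longrightarrow0\qquad(M\to\infty).
\end{equation}
For points $y_k\in\R^d$ to be chosen, define
\[
 g=M^{-d}\varphi\sum_{k\in G}e_{y_k}\beta_k,\qquad V=M^d\sum_{k\in G}e_{-y_k}\psi_kh.
\]
Then $g\in\JJ(E)$, $\norm g_A\lesssim_d1$, and
\[
 gV=\sum_{k\in G}\psi_kh+\sum_{\substack{k,k'\in G\\k\ne k'}}e_{y_k-y_{k'}}\beta_k\psi_{k'}h.
\]
Take the $y_k$ to be $2y,4y,8y,\ldots$ and let $|y|\to\infty$.
The points $y_k$ move apart, and so do the differences $y_k-y_{k'}$ with $k\ne k'$.
When finitely many functions in $C_0$ are translated apart, the supremum norm of their sum tends to the largest of their norms.
Thus for large $|y|$, \eqref{eq:single} gives $\norm V\le3\norm h$, and the last sum has norm $\lesssim_dM^{-d}\norm h$.
Together with \eqref{eq:bad}, this proves \eqref{eq:approx} when $M$ is large.

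Proposition~\ref{prop:division} now gives the factorization, and Lemma~\ref{lem:obstruction} gives the last assertion.
\end{proof}

\subsection{Riesz products and alternating sums}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Let $E$ be closed and $P\subset E$ perfect, and suppose that \eqref{eq:sums} fails for every $k\ge1$ and all portions.
We show that $E$ is not a Ditkin set.

\smallskip\noindent\textit{Step 1: cutoffs.}
Let $\Sigma_n$ be the set of $\sigma\in\{-1,0,1\}^n$ with $\sum_i\sigma_i=1$, and write $|\sigma|=\sum_i|\sigma_i|$.
For $p\in P^n$, put $\sigma p=\sum_i\sigma_ip_i$.
Call $p$ \emph{generic} if the points $\sigma p$, $\sigma\in\{-1,0,1\}^n$, are distinct, and if $\sigma p\notin E$ whenever $\sigma\in\Sigma_n$ and $|\sigma|\ge3$.
Each of these finitely many conditions defines an open dense subset of $P^n$.
For the first kind this holds because $P$ has no isolated points, and for the second it is our assumption.
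So generic tuples are dense.

Fix $\Delta\in C_c^\infty(B(0,2))$ equal to one on the closed unit ball.
For generic $p$, $s\in\{1/4,1/2\}$, and $\rho>0$, define
\[
 q_s(\xi)=\sum_{\sigma\in\Sigma_n}s^{|\sigma|}\Delta\bigl((\xi-\sigma p)/\rho\bigr),\qquad
 w=q_{1/4}-\tfrac12q_{1/2}.
\]
The Riesz product $R(x,\theta)=\prod_i\bigl(1+2s\cos2\pi(x\cdot p_i+\theta)\bigr)$ is nonnegative, and
\[
 |\check q_s(x)|=\rho^d|\check\Delta(\rho x)|\,\Bigl|\int_0^1R(x,\theta)e^{-2\pi i\theta}d\theta\Bigr|
 \le\rho^d|\check\Delta(\rho x)|\int_0^1R(x,\theta)\,d\theta.
\]
The last integral is a trigonometric polynomial in $x$, and its constant term is one by genericity.
The Riemann--Lebesgue lemma gives $\limsup_{\rho\to0}\norm{q_s}_A\le\norm\Delta_A$.
The terms with $|\sigma|=1$ cancel in $w$.
Hence, for small $\rho$, the balls $B(\sigma p,2\rho)$ are disjoint and
\begin{equation}\label{eq:w}
 w\in\JJ(E),\qquad\norm w_A\le2\norm\Delta_A.
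\end{equation}

\smallskip\noindent\textit{Step 2: a measure on $P$.}
We construct $2^r$ disjoint cells of level $r$, each the closure of a portion, starting with $P$ at level zero.
Given the cells of level $r-1$, choose a generic tuple $p$ of length $n=2^r$ with two points in each of the defining portions.
Choose $\rho\le1$ as in Step~1, and call the resulting function $w_r$.
The new cells are the closures of $P\cap B(p_i,\rho/n)$.
We take $\rho$ small enough that each lies in its parent.
Let $\mu$ be the probability measure that gives mass $2^{-r}$ to every cell of level $r$.
It has no atoms and is supported in $E$.

If $\xi_0,\ldots,\xi_{2k}$ lie in distinct cells of level $r$, their alternating sum is within $\rho$ of some $\sigma p$ with $\sigma\in\Sigma_n$ and $|\sigma|=2k+1$.
Therefore
\[
 w_r(\xi_0-\xi_1+\cdots+\xi_{2k})=c_k:=4^{-(2k+1)}-\tfrac12\,2^{-(2k+1)}.
\]
For a cell $I$, let $\mu_I$ be the restriction of $\mu$ to $I$, and let $\tilde\mu_I$ be its reflection in the origin.
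Consider the measures
\begin{equation}\label{eq:monomial}
 \nu=\mu_{I_0}*\tilde\mu_{I_1}*\mu_{I_2}*\cdots*\mu_{I_{2k}},\qquad k\ge0.
\end{equation}
Among $2k+1$ independent points with law $\mu$, two share a cell of level $r$ with probability $O_k(2^{-r})$.
Since the $w_r$ are uniformly bounded,
\begin{equation}\label{eq:eigen}
 w_r\nu\longrightarrow c_k\nu\quad\text{in total variation as }r\to\infty.
\end{equation}

\smallskip\noindent\textit{Step 3: the space $\MM$.}
Let $\mathcal P$ be the linear span of the measures \eqref{eq:monomial}, and let $\MM$ be its closure in $PM$.
If $g\in A$, subdividing the cells and using the continuity of $g$ shows that $g\nu$ is a limit in total variation of elements of $\mathcal P$.
So $\MM$ is stable under multiplication by $A$.

Put $z_I=\check\mu_I$, so that $|z_I|\le1$ and $\check\nu=z_{I_0}\bar z_{I_1}\cdots z_{I_{2k}}$.
If $k\ge1$, then $|\check\nu|\le|z_{I_0}|^2+|z_{I_1}|^2$, and $\nu\in\Sp$ by \eqref{eq:bessel}.
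For $k=0$, the function $z_I$ is the uniform limit of $z_I\bigl(1-(1-|z_I|^2)^j\bigr)$ as $j\to\infty$, and these polynomials contain only terms with $k\ge1$.
Thus $\MM\cap\Sp$ is dense in $\MM$.

\smallskip\noindent\textit{Step 4: approximate division.}
Let $0\ne h\in\mathcal P$ and $0<\eps<\norm h$.
Subdivide so that $h$ involves only cells of one level, and let $z(x)=(z_I(x))_I\in\C^N$, where $I$ runs over that level.
Call a function $Q$ on $\C^N$ \emph{equivariant} if $Q(e^{i\theta}z)=e^{i\theta}Q(z)$ for all real $\theta$.
Then $\check h(x)=Q(z(x))$ for an equivariant polynomial $Q$ in $z$ and $\bar z$.
Conversely, every such polynomial defines an element of $\mathcal P$.

Define on all of $\C^N$
\[
 H(z)=\frac{\norm h\,Q(z)}{\max(\norm h,|Q(z)|)},\qquad
 G(z)=\sum_{j\ge0}2^{-j}H(2^{j+2}z).
\]
Both functions are continuous and equivariant, and
\[
 H(z(x))=\check h(x),\qquad|G|\le2\norm h,\qquad G(z/4)-\tfrac12G(z/2)=H(z).
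\]
By the Stone--Weierstrass theorem and averaging over $\theta$, there is an equivariant polynomial $Q'$ within $\eps/2$ of $G$ on the closed unit polydisc.
Let $V\in\mathcal P$ have inverse transform $Q'(z(x))$.
Then $\norm V\le3\norm h$.
By \eqref{eq:eigen}, $(w_rV)^\vee$ converges uniformly to
\[
 Q'(z(x)/4)-\tfrac12Q'(z(x)/2),
\]
which is within $3\eps/4$ of $\check h(x)$.
In view of \eqref{eq:w}, the function $g=w_r$ satisfies \eqref{eq:approx} for large $r$.

Proposition~\ref{prop:division} gives $\mu=fT$ with $f\in\II(E)$ and $T\in PM$.
By Lemma~\ref{lem:obstruction}, $E$ is not a Ditkin set.
\end{proof}

\section{Proof of Theorem~\ref{thm:flat}}\label{sec:flat}

Theorem~\ref{thm:sums} places a sumset inside $E$.
The next lemma shows that such a sumset can have finite Hausdorff measure only if it has a flat piece.
Its proof follows the idea of Weil's converse to Haar's theorem \cite{Weil}.

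\begin{lemma}\label{lem:weil}
Let $\alpha>0$, and let $K,K'\subset\R^d$ be compact sets of positive $\HH^\alpha$ measure with $\HH^\alpha(K+K')<\infty$.
Then $\alpha$ is an integer, and $K'$ meets some affine $\alpha$-plane in a set of positive $\HH^\alpha$ measure.
\end{lemma}
\begin{proof}
Both sets have finite measure, since $K+K'$ contains a translate of each.
Put $s=\HH^\alpha(K)$ and
\[
 D(t)=\HH^\alpha\bigl(K\triangle(K+t)\bigr)=2s-2\HH^\alpha\bigl(K\cap(K+t)\bigr).
\]
The function $D$ is even and subadditive.
It is lower semicontinuous, by Fatou's lemma and the compactness of $K$.
If $D(t)<2s$, then $|t|\le\diam K$, and comparing the barycenters of $K$ and $K+t$ gives $s|t|\le2D(t)\diam K$.
Thus $D(t-t')$ is an invariant metric on $\R^d$ whose topology is at least as fine as the Euclidean one.
It is complete: a $D$-Cauchy sequence has a Euclidean limit, and lower semicontinuity gives convergence in $D$.

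The balls $G_r=\{D\le r\}$ are closed in $\R^d$.
We claim that $G_{s/2}$ is $D$-compact.
The indicators of the sets $K+t$, $t\in K'$, lie in the separable space $L^1(K+K',\HH^\alpha)$, so $K'$ is $D$-separable.
Hence, for each $r>0$, countably many translates of $G_r$ cover $K'$.
It follows that $G_r$ contains a compact set $K_r$ with $0<\HH^\alpha(K_r)<\infty$.
On the other hand, if $F\subset G_s$ is compact with finite measure, Fubini's theorem gives
\begin{equation}\label{eq:fubini}
\begin{aligned}
 \tfrac s2\HH^\alpha(F)&\le\int_F\HH^\alpha\bigl(K\cap(K+t)\bigr)\,d\HH^\alpha(t)\\
 &=\int_K\HH^\alpha\bigl(F\cap(\xi-K)\bigr)\,d\HH^\alpha(\xi)\le s^2.
\end{aligned}
\end{equation}
Let $r\le s/2$, and suppose that $t_1,\ldots,t_N\in G_{s/2}$ have mutual $D$-distances greater than $2r$.
The sets $t_j+K_r$ are disjoint and lie in $G_s$, so $N\le2s/\HH^\alpha(K_r)$.
Thus $G_{s/2}$ is totally bounded and complete, which proves the claim.

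So $(\R^d,D)$ is a locally compact abelian group.
Every such group has an open subgroup isomorphic to $\R^a\times H$ with $H$ compact \cite[Theorem~2.4.1]{Rudin}.
Here $H$ is also compact in the Euclidean topology, hence trivial.
A continuous homomorphism $\R^a\to\R^d$ is linear, so the open subgroup is an $a$-dimensional subspace $Y$ with its usual topology.

Being $D$-separable, $K'$ meets only countably many cosets of $Y$.
One of them meets $K'$ in a set of positive $\HH^\alpha$ measure, and hence $a\ge\alpha$.
Finally, $G_s$ contains a ball $F$ of $Y$.
Repeating \eqref{eq:fubini} with $\HH^a$ as the measure on $F$ gives $\HH^a(F)\le2\HH^a(K)$.
Thus $\HH^a(K)>0$, and $a\le\alpha$ because $\HH^\alpha(K)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
If $\alpha$ is not an integer, let $E'=E$.
Otherwise, obtain $E'$ by deleting from $E$ every affine $\alpha$-plane that meets it in positive $\HH^\alpha$ measure.
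There are only countably many such planes, since two of them intersect in a null set.
We must show that $\HH^\alpha(E')=0$.

If not, restrict $\HH^\alpha$ to a compact subset of $E'$ of positive measure, and let $P$ be the support of the restriction.
Then $P$ is perfect, and all its portions have positive measure.
By Theorem~\ref{thm:sums}, $E$ contains a translate of $\overline{P_0}+\overline{P_2}$ for two portions $P_0,P_2$.
This compact sumset has finite measure.
By Lemma~\ref{lem:weil}, $\alpha$ is an integer and $E'$ meets an $\alpha$-plane in positive measure.
This contradicts the definition of $E'$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Submanifolds}

\begin{corollary}
A connected embedded $C^2$ submanifold that is closed as a subset of $\R^d$ is a Ditkin set if and only if it is an affine subspace.
\end{corollary}
\begin{proof}
Affine subspaces are Ditkin sets.
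Conversely, let the manifold be a Ditkin set of dimension $m$, where we may assume $0<m<d$.
Write it locally as the graph of a $C^2$ map $\Phi$.
By Theorem~\ref{thm:flat}, almost all of the domain is covered by countably many sets on each of which $\Phi$ agrees with an affine map.
The derivative of a $C^1$ function vanishes almost everywhere on its zero set.
Applying this twice gives $D^2\Phi=0$ almost everywhere, hence everywhere.
The manifold is therefore locally affine.
Being connected and closed, it is an affine subspace.
\end{proof}

\subsection{Helson sets}
A compact set is a \emph{Helson set} if the total variation of every measure $\nu$ on it is at most a fixed multiple of $\norm\nu$.

\begin{corollary}\label{cor:helson}
A compact Helson set in $\R^d$ is a Ditkin set if and only if it is countable.
\end{corollary}
\begin{proof}
Countable closed sets are Ditkin sets.
An uncountable Ditkin set $E$ has a perfect subset, so by Theorem~\ref{thm:sums} it contains the sum of two infinite sets.
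For every $n$ it therefore contains $n^2$ distinct points $p_j+q_k$, $1\le j,k\le n$.
The measure $\nu=\sum_{j,k}e^{2\pi ijk/n}\delta_{p_j+q_k}$ has total variation $n^2$.
Since its coefficient matrix has operator norm $\sqrt n$, we have $\norm\nu\le n^{3/2}$.
So $E$ is not a Helson set.
\end{proof}

Perfect Kronecker sets in $\R$ are Helson sets of synthesis \cite{Rudin,Var}, and by the corollary they are not Ditkin sets.
The assertion that Helson sets of synthesis are Ditkin sets appeared in \cite{LU}; as we recall, that paper was later retracted.
Corollary~\ref{cor:helson} shows that the assertion is false.

\subsection{A convolution equation}
Apply Theorem~\ref{thm:null} to arclength on the unit circle.
We obtain $F\in L^1(\R^2)$ and $U\in L^\infty(\R^2)$ with
\[
 \widehat F(\xi)=0\quad(|\xi|=1),\qquad (F*U)(x)=J_0(2\pi|x|).
\]
Convolution with $F$ annihilates every plane wave of unit frequency.
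Nevertheless, it maps a bounded function to the average of those waves.

\section{Examples}\label{sec:ex}

\subsection{Necessity of the hypotheses}
A closed cube is a Ditkin set and a set of multiplicity.
So nowhere density cannot be omitted from Corollary~\ref{cor:cantor}.
A segment is a Ditkin set with infinite $\HH^\alpha$ measure for $0<\alpha<1$.
So local finiteness cannot be omitted from Theorem~\ref{thm:flat}.
Finally, take segments of length $2^{-j}$ issuing from the origin of $\R^2$ in distinct directions.
Their union is a compact Ditkin set of finite length, so infinitely many planes may be needed in Theorem~\ref{thm:flat}(ii).

\subsection{Sets that are not covered}
Our conditions are necessary, and we do not claim that they characterize Ditkin sets.
The closed disc in $\R^2$ satisfies all of them, and we do not decide whether it is a Ditkin set.
Nor do we decide whether $\R$ contains an uncountable nowhere dense Ditkin set.
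A compact example would be a set of uniqueness, would not be a Helson set, and would have $\HH^\alpha$ measure zero or infinite for every $\alpha>0$.

\section*{Use of AI tools}
This manuscript was written by an AI system.
The attributions and bibliographic details of the classical works are given from memory.

\end{document}
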